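\documentclass[11pt]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{defi}{Definition}
\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newcommand{\C}{\mathbb{C}}
\newcommand{\db}{\bar\partial}

\title{Linearisation near a submanifold with non-Abelian flat normal bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $Y$ be a compact K\"ahler submanifold of a complex manifold, with unitary flat normal bundle. The theorems of Ueda and Koike show that a formal linearisation of the equations of $Y$ can be replaced by a convergent one when the holonomy is virtually Abelian and Diophantine. We treat an arbitrary holonomy group $G$. We prove that no arithmetic condition is needed if every polynomial semi-invariant of the identity component $G^0$ is invariant, for instance if $G^0$ is semisimple, or is $U(r)$ with $r\geq 2$. Among connected groups this criterion is also necessary. For the remaining groups, a Brjuno condition on the characters of $G^0$ is enough. No non-resonance hypothesis is made. When the canonical bundle of $Y$ is ample, the same statements hold for holomorphic tubular neighbourhoods.
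\end{abstract}

\section{Linearisability}

Throughout, $Y$ is a compact connected K\"ahler manifold of dimension $n\geq 1$, embedded with codimension $r$ in a complex manifold $X$, and $\mathcal I$ is its ideal sheaf. Only the germ of $X$ along $Y$ matters, and $X$ need not be K\"ahler. The normal bundle $N$ is assumed to be unitary flat, that is, associated with a representation
$$\rho:\pi_1(Y)\to U(V),\qquad V=\C^r .$$
So $Y$ is covered by open sets $U_j$ carrying trivialisations of $N$ whose transition matrices $T_{jk}$ are unitary and locally constant. The problem is to extend this linear structure to a neighbourhood of $Y$.

\begin{defi}[See \cite{Ue,Ko,GS}]
A system of equations for $Y$ is a family of holomorphic maps $w_j$ from a neighbourhood of $U_j$ in $X$ to $V$, vanishing on $Y$, whose differentials induce the given trivialisations of $N$.
\begin{itemize}
\item $Y$ is of infinite type if for each $m$ there is a system with $w_j=T_{jk}w_k \bmod \mathcal I^m$.
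\item $Y$ is vertically linearisable if there is a system with $w_j=T_{jk}w_k$.
\item $Y$ has a holomorphic tubular neighbourhood if the germs $(X,Y)$ and $(N,Y)$ are isomorphic by a map which is the identity on $Y$. It has a formal tubular neighbourhood if this holds for the infinitesimal neighbourhoods of each order.
\end{itemize}
\end{defi}

A vertical linearisation makes $Y$ a leaf of a holomorphic foliation with holonomy $\rho$, and $|w_j|^2$ is then a plurisubharmonic function near $Y$. It is built order by order, by solving a cohomological equation in each of the flat bundles
$$E_k=S^kN^*\otimes N,\qquad k\geq 2 .$$
The obstructions lie in $H^1(Y,E_k)$. Even when they vanish, small divisors can make the series diverge, as Arnold \cite{Ar} found for elliptic curves in surfaces; see \cite{FT} for recent examples. The basic convergence result is due to Ueda for curves in surfaces, and to Koike in higher codimension.

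\begin{thm*}[Ueda \cite{Ue}, Koike \cite{Ko}]
Assume that $\rho$ has finite image, or that on a finite unramified covering $N$ becomes a direct sum of flat line bundles satisfying a Diophantine condition. If $Y$ is of infinite type, then it is vertically linearisable.
\end{thm*}

In this statement the image of $\rho$ is virtually Abelian, which is exceptional: on a curve of genus at least $2$, a general stable bundle of degree $0$ has holonomy dense in $U(r)$. Gong and Stolovitch \cite{GS} allow any unitary flat $N$ with $H^0(Y,E_k)=0$ for $k\geq2$, but they assume a Siegel type bound on products of the norms of the operators solving the cohomological equations. Which properties of a general monodromy control these norms is asked in \cite[Question 6.5]{Si}, where $Y$ may also be singular. The norms are bounded if $\rho$ has a spectral gap. For dense subgroups of compact simple groups the gap is proved when the matrices have algebraic entries \cite{BG,BS}, and to our knowledge it is open otherwise.

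Our aim is to solve the convergence problem, for smooth $Y$, with no such assumption. The answer involves only the characters of the holonomy group.

\begin{defi}\label{defdio}
The holonomy group $G$ is the closure of $\Gamma=\rho(\pi_1(Y))$. Its identity component is $G^0$, and $G'$ is the commutator subgroup of $G^0$. Let $\gamma_1,\dots,\gamma_p$ generate $\Gamma\cap G^0$, which has finite index in $\Gamma$.
\begin{itemize}
\item A proper semi-invariant of $G$ is a polynomial $P\neq0$ on $V$ such that $P\circ g=\chi(g)P$ for all $g\in G^0$, where $\chi$ is a non-trivial character of $G^0$.
\item Let $\omega(m)$ be the minimum of $1$ and of the numbers $\max_i|\chi(\gamma_i)-1|$, where $\chi$ runs over the non-trivial characters of $G^0$ occurring in $S^kV^*\otimes V$ for some $2\leq k\leq m$. The representation $\rho$ is centrally Diophantine if
$$\sum_{j=1}^\infty 2^{-j}\ln\frac1{\omega(2^j)}<\infty .$$
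\end{itemize}
\end{defi}

Characters are always of dimension one here. Since $\Gamma\cap G^0$ is dense in $G^0$, we have $\omega(m)>0$, and a change of generators modifies $\omega$ by a bounded factor. When $G$ is a torus, this is the Brjuno condition \cite{Br} in the form used for commuting germs in \cite{St}. We prove three theorems.

\begin{thm}\label{thm1}
Assume that $G$ has no proper semi-invariant. Then $Y$ is vertically linearisable if and only if it is of infinite type. If moreover the canonical bundle of $Y$ is ample, then $Y$ has a holomorphic tubular neighbourhood if and only if it has a formal one.
\end{thm}

The hypothesis holds when $G^0$ is semisimple, whatever its representation on $V$, and when $G^0=U(r)$ with $r\geq2$. It depends only on $G$, so $\rho$ may be approximated arbitrarily fast by degenerate representations. For the other groups an arithmetic condition remains, but it concerns only flat line bundles on a finite covering of $Y$.

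\begin{thm}\label{thm2}
The conclusions of Theorem \ref{thm1} hold whenever $\rho$ is centrally Diophantine.
\end{thm}

The holonomy group becomes connected on a finite unramified covering of $Y$. For connected groups the hypothesis of Theorem \ref{thm1} cannot be weakened.

\begin{thm}\label{thm3}
Let $G\subset U(V)$ be a closed connected subgroup with a proper semi-invariant. There is a compact curve $Y\subset X$ of genus at least $2$, with unitary flat normal bundle of holonomy group $G$, which has a formal tubular neighbourhood and is not vertically linearisable.
\end{thm}

Here is an example of the effect of non-commutativity. Let $Y=A\times B$, with $A$ an elliptic curve and $B$ a curve of genus at least $2$. Let $N=\mathcal L\boxtimes F$, where $\mathcal L$ is a non-torsion line bundle of degree $0$ on $A$ and $F$ is unitary flat of rank $r\geq2$ on $B$. By the K\"unneth formula $H^1(Y,E_k)=0$ for $k\geq2$, so every embedding with this normal bundle is of infinite type. If $F$ is trivial, some of these embeddings are not vertically linearisable for suitable $\mathcal L$ (see section 5.1). If $F$ has holonomy group $SU(r)$, then $G=U(r)$, and all of them are vertically linearisable, for every $\mathcal L$.

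The proofs are organised as follows.
\begin{itemize}
\item Section 2 turns the problem into a $\db$ equation on $Y$ and introduces the norms.
\item Section 3 shows that the semisimple part of $G$ costs only a power of $\ln k$ at order $k$, and that the derivatives of the solutions have no small divisors at all.
\item Section 4 combines these two estimates in a quadratic iteration and proves Theorems \ref{thm1} and \ref{thm2}.
\item Section 5 proves Theorem \ref{thm3} and applies the criterion to stable bundles.
\end{itemize}

\section{The Cauchy--Riemann operator near $Y$}

\subsection{Fibre coordinates}

We use a standard substitute for the exponential map. Take holomorphic charts $\varphi_j$ of $X$ and a subordinate partition of unity $\theta_j$. For $y$ near $x$, put
$$\ell_x(y)=\sum_j\theta_j(x)\,(d_x\varphi_j)^{-1}\big(\varphi_j(y)-\varphi_j(x)\big)\in T_xX .$$
This is smooth in $(x,y)$ and holomorphic in $y$, and its differential at $y=x$ is the identity. Let $e_x$ be its local inverse. Choose a smooth $\C$-linear splitting $\sigma:N\to TX|_Y$. Then
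$$\Phi(z,w)=e_z(\sigma w),\qquad z\in Y,\ w\in N_z,$$
is a diffeomorphism between neighbourhoods of $Y$ in $N$ and in $X$, holomorphic on each fibre. We identify these neighbourhoods by $\Phi$.

Locally, $z$ denotes holomorphic coordinates on $Y$, and $w$ the coordinates of a flat unitary trivialisation. The operators $\partial,\db$ differentiate in $z$ with $w$ fixed, and a dot denotes the natural contraction.

\begin{prop}\label{propcoord}
There are series $\mu=\sum_{k\geq1}\mu_k$ and $\nu=\sum_{k\geq2}\nu_k$, where $\mu_k$ and $\nu_k$ are smooth $(0,1)$-forms on $Y$ with values in $S^kN^*\otimes TY$ and $E_k$, with the following properties. Their sums are smooth near $Y$ and holomorphic in $w$. A $C^1$ function $f(z,w)$, holomorphic in $w$, is holomorphic on $X$ if and only if
\begin{equation}\label{eqL}
Lf:=\db f+\mu\cdot\partial f+\partial_wf\cdot\nu=0 .
\end{equation}
\end{prop}

\begin{proof}
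Take a holomorphic chart $F=(F',F'')$ of $X$ such that $Y=\{F''=0\}$, $F'|_Y=z$, and $dF''$ induces the flat trivialisation. As functions of $(z,w)$, its components are holomorphic in $w$ and
$$F'=z+O(w),\qquad F''=w+O(w^2).$$
The matrix $J=\partial F/\partial(z,w)$ is invertible near $w=0$. Define $(\mu_{\bar\imath},\nu_{\bar\imath})=-J^{-1}\partial_{\bar z_i}F$. Both components are $O(w)$. Since $\partial_zF''$ and $\partial_{\bar z}F''$ are $O(w^2)$, the last $r$ equations give $\nu_{\bar\imath}=O(w^2)$.

The $n+r$ independent vector fields
$$\partial_{\bar z_i}+\mu_{\bar\imath}\cdot\partial_z+\nu_{\bar\imath}\cdot\partial_w,\qquad \partial_{\bar w_a}$$
annihilate $F$, so they span $T^{0,1}X$. This gives the criterion \eqref{eqL}, and shows that $\mu,\nu$ do not depend on $F$. The changes of coordinates have the form $z'=z'(z)$, $w'=Tw$ with $T$ constant, so $\mu$ and $\nu$ are global tensors.
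\end{proof}

\subsection{Formal solutions}

From here on, a series is a formal series in $w$ with smooth coefficients, and an operator is any expression \eqref{eqL} with series $\mu=O(w)$, $\nu=O(w^2)$.

\begin{defi}
A fibre map is a series $W=w+\sum_{k\geq2}W_k$, where $W_k$ is a smooth section of $E_k$. An operator $L$ is of infinite type if for each $M$ there is a fibre map $W$ with $LW=O(w^M)$.
\end{defi}

If $Y$ is of infinite type, so is the operator of Proposition \ref{propcoord}. Indeed, the Taylor series in $w$ of a system with $w_j=T_{jk}w_k \bmod \mathcal I^M$ glue in degrees less than $M$, and $L$ does not lower the order in $w$. Conversely, if $LW=0$ and $W$ converges in $C^1$ near $Y$, then the local expressions of $W$ form a vertical linearisation.

Fibre maps form a group under composition in $w$. For a fibre map $h$, the chain rule gives $L(f\circ h)=(L'f)\circ h$, where $L'$ is the operator with coefficients
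\begin{equation}\label{eqchange}
\mu'=\mu\circ h^{-1},\qquad \nu'=(Lh)\circ h^{-1}.
\end{equation}
In particular $L'$ is of infinite type if $L$ is.

For a smooth section $u$ of a unitary flat bundle on $Y$, the K\"ahler identities give
\begin{equation}\label{eqkahler}
\|\partial u\|_{L^2}=\|\db u\|_{L^2}.
\end{equation}
So holomorphic sections are parallel. This is what allows us to dispense with a non-resonance hypothesis.

\begin{prop}\label{propformal}
Let $L$ be of infinite type with $\nu=O(w^m)$, $m\geq2$. There is $u=\sum_{k=m}^{2m-2}u_k$, where $u_k$ is a smooth section of $E_k$ which is $L^2$-orthogonal to the parallel sections, such that
\begin{equation}\label{eqlin}
\db u+\mu\cdot\partial u+\nu=O(w^{2m-1}).
\end{equation}
\end{prop}

\begin{proof}
Take a fibre map with $LW=O(w^{2m-1})$. Suppose that $W=w+W_k+O(w^{k+1})$ with $2\leq k<m$. The term of degree $k$ in $LW$ is $\db W_k$, so $W_k$ is parallel: it is a polynomial map with constant coefficients in flat trivialisations. Hence
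$$L(W_k\circ W)=(\partial_wW_k\circ W)\cdot LW=O(w^{2m-1}),$$
and we may replace $W$ by $W-W_k\circ W=w+O(w^{k+1})$. After finitely many steps, $W=w+O(w^m)$.

Now $\partial_w(W-w)\cdot\nu=O(w^{2m-1})$, so the part $u$ of $W-w$ of degree at most $2m-2$ satisfies \eqref{eqlin}. This equation involves only $\db u$ and $\partial u$. We can therefore subtract from each $u_k$ its projection on the parallel sections.
\end{proof}

\subsection{Norms}

The ranks of the $E_k$ are unbounded when $r\geq2$, and our constants must not depend on them. Fix a finite covering of $Y$ by coordinate balls $U_j$, each relatively compact in a larger ball carrying a flat unitary trivialisation. Tensor spaces get the Hilbert--Schmidt norm, with $S^kV^*\subset(V^*)^{\otimes k}$, and with coordinate frames for the indices coming from $Y$. Symmetrisation and the contraction of two tensors then have norm at most $1$.

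Let $s=2n+2$. For a section $f$, or any family of tensor valued functions on the $U_j$, put
$$\|f\|=C_0\max_j\|f\|_{H^s(U_j)} .$$
The Sobolev, Poincar\'e and interior elliptic inequalities used below hold for vector valued functions with the scalar constants, as one sees by summing their squares over the components. In each term of Leibniz's formula one factor carries at most $n+1$ derivatives, and its supremum is bounded by the $H^s$ norm. So we can fix $C_0$ such that $\|b(f,g)\|\leq\|f\|\,\|g\|$ for every constant bilinear map $b$ of norm at most $1$.

Since the $T_{jk}$ are constant and unitary, slightly enlarging the balls changes the norm of a global section by a bounded factor, independent of the flat bundle. For a series $f=\sum f_k$ we put
$$|f|_R=\sum_k\|f_k\|R^k .$$

\begin{lem}\label{lemnorm}
Let $f,g$ be series, and let $u=O(w^2)$ be a series with values in $N$.
\begin{enumerate}
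\item $|f\cdot g|_R\leq|f|_R|g|_R$.
\item If $f$ has degree at most $d$, then $|\partial_wf\cdot\nu|_R\leq (d/R)\,|f|_R|\nu|_R$.
\item $|f\circ(w+u)|_R\leq|f|_{R+|u|_R}$.
\item If $|u|_{R+\eta}\leq\eta$ and $(w+u)^{-1}=w+v$, then $|v|_R\leq\eta$.
\end{enumerate}
\end{lem}

\begin{proof}
The first two points follow from the choice of $C_0$. For the third, view $f_k$ as a symmetric multilinear map. Then
$$f_k(w+u)=\sum_i\binom ki f_k(\underbrace{u,\dots,u}_{i},w,\dots,w),$$
and the term of index $i$ is obtained by $i$ contractions and a symmetrisation. Its norm is at most $\binom ki\|f_k\|\,|u|_R^iR^{k-i}$. For the last point, start from $0$ and iterate $v\mapsto-u\circ(w+v)$. Each coefficient eventually equals that of the inverse, and all iterates have norm at most $\eta$ by the third point.
\end{proof}

A homogeneous polynomial $\sum c_\alpha w^\alpha$ of degree $k$ has squared norm $\sum|c_\alpha|^2\alpha!/k!\leq\sum|c_\alpha|^2$. By Cauchy's inequalities, a function which is smooth in $(z,w)$ and holomorphic in $w$ thus has finite norm for small $R$. In particular the series of Proposition \ref{propcoord} satisfy $|\mu|_R=O(R)$ and $|\nu|_R=O(R^2)$.

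\section{Small divisors}

\subsection{Almost invariant vectors}

Fix a finite symmetric generating set $S$ of $\pi_1(Y)$. It acts through $\rho$ and defines a word length on $\Gamma$.

\begin{prop}\label{propgap}
There are constants $C,c>0$ such that for every $k\geq2$ and every vector $v$ of $H=S^kV^*\otimes V$,
$$\operatorname{dist}(v,H^G)\leq\kappa_k\max_{\gamma\in S}|\gamma v-v|,\qquad \kappa_k=C\left((\ln k)^c+\frac1{\omega(k)}\right).$$
\end{prop}

The semisimple part of this estimate is known. It comes from the Solovay--Kitaev theorem \cite{Ki,DN}, and in this form goes back to Dolgopyat \cite{Do}; see also \cite{Va}, and \cite{DK} for its use in a linearisation problem on spheres. We include the short proof.

\begin{proof}
The group $G'$ is compact, connected and semisimple, possibly trivial. Distances in it are measured with the operator norm on $V$.

\begin{lem}[Solovay--Kitaev]\label{lemSK}
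For $0<\varepsilon\leq1/2$, every element of $G'$ is within $\varepsilon$ of an element of $\Gamma$ of length at most $C(\ln 1/\varepsilon)^c$.
\end{lem}

\begin{proof}[Proof of the Lemma]
Let $\Gamma_l$ be the set of elements of $\Gamma\cap G'$ of length at most $l$. The group $\Gamma\cap G'$ is dense in $G'$, because it contains the commutators of $\Gamma\cap G^0$. So for any $\varepsilon_0>0$, some $\Gamma_{l_0}$ is $\varepsilon_0$-dense.

The Lie algebra of $G'$ has a basis of the form $[A_i,B_i]$, $1\leq i\leq d$. Suppose that $\Gamma_l$ is $\varepsilon$-dense, with $\varepsilon$ small. Any $g\in G'$ can be written $\gamma\exp(\sum t_i[A_i,B_i])$ with $\gamma\in\Gamma_l$ and $t_i=O(\varepsilon)$. Put $a_i=\exp(\operatorname{sgn}(t_i)|t_i|^{1/2}A_i)$ and $b_i=\exp(|t_i|^{1/2}B_i)$. Then
$$g=\gamma\prod_ia_ib_ia_i^{-1}b_i^{-1}+O(\varepsilon^{3/2}).$$
Replace $a_i,b_i$ by elements of $\Gamma_l$ at distance at most $\varepsilon$. The identity
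$$aba^{-1}b^{-1}-1=\big((a-1)(b-1)-(b-1)(a-1)\big)a^{-1}b^{-1}$$
shows that the error remains $O(\varepsilon^{3/2})$. Thus $\Gamma_{(4d+1)l}$ is $\varepsilon^{5/4}$-dense, provided $\varepsilon\leq\varepsilon_0$ and $\varepsilon_0$ is small enough. After $i$ steps, words of length $(4d+1)^il_0$ give the precision $\varepsilon_0^{(5/4)^i}$, which proves the Lemma.
\end{proof}

Let $\eta=\max_{\gamma\in S}|\gamma v-v|$. Since $G'$ and $G^0$ are normal in $G$, the orthogonal decomposition
$$H=(H^{G'})^\perp\oplus\big(H^{G'}\cap(H^{G^0})^\perp\big)\oplus H^{G^0}$$
is $G$-invariant. Write $v=v_1+v_2+v_3$ accordingly. An element of length $l$ moves each $v_i$ by at most $l\eta$.

Two unitary matrices at distance $\varepsilon$ act on $H$ by operators at distance at most $(k+1)\varepsilon$. Lemma \ref{lemSK} with $\varepsilon=1/(2k+2)$ gives
$$|gv_1-v_1|\leq C(\ln k)^c\eta+\tfrac12|v_1|\qquad\text{for all }g\in G'.$$
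The mean of $gv_1$ over $G'$ is zero, so $|v_1|\leq2C(\ln k)^c\eta$.

The torus $G^0/G'$ acts on the second summand, which is therefore an orthogonal sum of eigenspaces for non-trivial characters. Hence
$$\omega(k)^2|v_2|^2\leq\sum_i|\gamma_iv_2-v_2|^2\leq C\eta^2 .$$
Finally the finite group $G/G^0$ acts on the third summand and is generated by $S$. So $v_3$ is within $C\eta$ of its mean over this group, which lies in $H^G$.
\end{proof}

\begin{prop}\label{propinv}
If $G$ has no proper semi-invariant, then $\inf_m\omega(m)>0$. In particular $\rho$ is centrally Diophantine.
\end{prop}

\begin{proof}
The algebra $\C[V]^{G'}$ is spanned by eigenvectors of the torus $G^0/G'$, so by hypothesis $G^0$ acts trivially on it. By Hilbert's finiteness theorem for compact groups, $(\C[V]\otimes V)^{G'}$ is a finitely generated module over $\C[V]^{G'}$. Choose generators which are eigenvectors of $G^0/G'$. Every character of $G^0$ is trivial on $G'$, so one which occurs in $\C[V]\otimes V$ is the character of one of these generators. There are only finitely many of them.
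\end{proof}

Theorem \ref{thm1} is thus a special case of Theorem \ref{thm2}.

\subsection{The cohomological equation}

We now pass from the group to the manifold. For flat line bundles, an $L^2$ approach to Ueda's estimate was developed by Hashimoto and Koike \cite{HK}.

\begin{prop}\label{propdbar}
There is a constant $C_1$ such that every smooth section $u$ of $E_k$, $k\geq 2$, satisfies
\begin{equation}\label{eqgrad}
\|\partial u\|\leq C_1\|\db u\| .
\end{equation}
If $u$ is orthogonal to the parallel sections, then also
\begin{equation}\label{eqsol}
\|u\|\leq C_1\kappa_k\|\db u\| .
\end{equation}
\end{prop}

\begin{proof}
For balls $U\Subset U'$ and $t\geq1$ we have the interior estimate
\begin{equation}\label{eqell}
\|f\|_{H^t(U)}\leq C\big(\|\db f\|_{H^{t-1}(U')}+\|f\|_{L^2(U')}\big).
\end{equation}
Apply it with $t=s$ to the functions $\partial_{z_i}u$. It gives $\|\partial u\|\leq C(\|\db u\|+\|\partial u\|_{L^2})$, and \eqref{eqgrad} follows from \eqref{eqkahler}.

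By \eqref{eqell} and \eqref{eqkahler} again, the second inequality reduces to $\|u\|_{L^2}\leq C\kappa_k\|du\|_{L^2}$. Lift $u$ to an equivariant function from the universal covering of $Y$ to $H=S^kV^*\otimes V$. In this covering, fix a compact set $D$ which projects onto $Y$, and a relatively compact connected domain $\Omega$ with smooth boundary containing $D$ and the $\gamma D$, $\gamma\in S$. Let $v$ be the mean of $u$ on $\Omega$. The Poincar\'e inequality gives
$$\|u-v\|_{L^2(\Omega)}\leq C\|du\|_{L^2(Y)}.$$
By equivariance, $\|u-v\|_{L^2(\gamma D)}=\|\gamma u-v\|_{L^2(D)}$, and by unitarity, $\|u-v\|_{L^2(D)}=\|\gamma u-\gamma v\|_{L^2(D)}$. Hence $|\gamma v-v|\leq C\|du\|_{L^2}$ for $\gamma\in S$. Proposition \ref{propgap} provides $v_0\in H^G$, that is a parallel section, with $\|u-v_0\|_{L^2}\leq C\kappa_k\|du\|_{L^2}$. By orthogonality, $\|u\|_{L^2}\leq\|u-v_0\|_{L^2}$.
\end{proof}

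Note that \eqref{eqsol} alone would not be enough. Equation \eqref{eqlin} is a triangular system of $m-1$ equations, and solving them in turn with \eqref{eqsol} would lose the product of the $\kappa_k$, which grows faster than any exponential. But the equations are coupled only through $\partial u$, and \eqref{eqgrad} has no loss.

\section{Convergence}

\subsection{Vertical linearisation}

\begin{prop}\label{propconv}
Assume that $\rho$ is centrally Diophantine. Let $L$ be an operator of infinite type such that $|\mu|_R$ and $|\nu|_R$ are finite for some $R>0$. Then there is a fibre map $W$ with $LW=0$ and $|W-w|_{R'}<\infty$ for some $R'>0$.
\end{prop}

\begin{proof}
We double the order at each step, as in Brjuno's method \cite{Br}. For $j\geq0$ put
$$m_j=2^j+1,\qquad \Lambda_j=\max(1,C_1\kappa_{2^{j+1}}),\qquad \delta_j=2^{-j-3},\qquad \varepsilon_j=\frac{\delta_j}{2\Lambda_j}.$$
The sequences $\kappa_k$ and $\Lambda_j$ are non-decreasing, and $\sum2^{-j}\ln\Lambda_j<\infty$ by hypothesis. We construct radii $R_j$ and operators $L_j$ of infinite type, with $L_0=L$, whose coefficients satisfy
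\begin{equation}\label{eqind}
\nu^{(j)}=O(w^{m_j}),\qquad |\nu^{(j)}|_{R_j}\leq\varepsilon_jR_j,\qquad |\mu^{(j)}|_{R_j}\leq\frac1{2C_1}.
\end{equation}
For $j=0$ this holds when $R_0$ is small enough.

Assume \eqref{eqind} at step $j$, and write $\mu,\nu,R$ for the data of this step. Let $u$ be given by Proposition \ref{propformal}. It has degree at most $2m_j-2=2^{j+1}$, so all its norms are finite. By \eqref{eqlin} and \eqref{eqgrad},
$$|\db u|_R\leq|\nu|_R+|\mu|_R|\partial u|_R\leq|\nu|_R+\tfrac12|\db u|_R .$$
Thus $|\db u|_R\leq2|\nu|_R$, and Proposition \ref{propdbar} gives
\begin{equation}\label{equ}
|\mu\cdot\partial u|_R\leq|\nu|_R,\qquad |u|_R\leq2\Lambda_j|\nu|_R\leq\delta_jR .
\end{equation}

Put $h_j=w+u$. We have
$$L_jh_j=(\db u+\mu\cdot\partial u+\nu)+\partial_wu\cdot\nu=O(w^{m_{j+1}}).$$
The bracket equals the part of $\mu\cdot\partial u+\nu$ of degree at least $m_{j+1}$. By \eqref{equ} and Lemma \ref{lemnorm},
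$$|L_jh_j|_R\leq(2+2^{j+1}\delta_j)|\nu|_R\leq3\varepsilon_jR .$$
Let $L_{j+1}$ be the transform \eqref{eqchange} of $L_j$ by $h_j$, and let $R^-=(1-\delta_j)R$. The last point of Lemma \ref{lemnorm} gives $|h_j^{-1}-w|_{R^-}\leq\delta_jR$. The third point then gives
$$|\mu^{(j+1)}|_{R^-}\leq|\mu|_R,\qquad |\nu^{(j+1)}|_{R^-}\leq3\varepsilon_jR\leq4\varepsilon_jR^- .$$
Define $\tau_j\in(0,1)$ and $R_{j+1}$ by
$$\tau_j^{\,2^{j+1}}=\frac{\varepsilon_{j+1}}{4\varepsilon_j}=\frac{\Lambda_j}{8\Lambda_{j+1}},\qquad R_{j+1}=\tau_jR^- .$$
Since $\nu^{(j+1)}$ has order at least $2^{j+1}+1$, we obtain \eqref{eqind} at step $j+1$.

We have $\sum\delta_j=1/4$ and $\sum\ln(1/\tau_j)\leq\sum2^{-j-1}\ln(8\Lambda_{j+1})<\infty$. So the $R_j$ decrease to a limit $R_\infty>0$.

It remains to compose the $h_j$. Let $W^{(0)}=w$ and $W^{(j+1)}=h_j\circ W^{(j)}$. These fibre maps converge formally to a fibre map $W$. Since $LW^{(j)}=\nu^{(j)}\circ W^{(j)}=O(w^{m_j})$, we have $LW=0$. Put $R'=R_\infty/2$ and $t_j=R'+|W^{(j)}-w|_{R'}$. By \eqref{equ}, $|h_j-w|_t\leq\delta_jt$ for all $t\leq R_j$. So if $t_j\leq R_\infty$, Lemma \ref{lemnorm} gives $t_{j+1}\leq(1+\delta_j)t_j$. By induction,
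$$t_j\leq R'\prod_{i<j}(1+\delta_i)\leq e^{1/4}R'<R_\infty$$
for all $j$, and hence $|W-w|_{R'}\leq R'$.
\end{proof}

\subsection{Retractions}

A retraction modulo $\mathcal I^M$ is a family of local holomorphic maps from $X$ to $Y$ which are the identity on $Y$ and agree modulo $\mathcal I^M$.

\begin{prop}\label{propretr}
Assume that $Y$ has ample canonical bundle, is vertically linearisable, and has a retraction modulo $\mathcal I^M$ for each $M$. Then there is a holomorphic retraction from a neighbourhood of $Y$ onto $Y$.
\end{prop}

\begin{proof}
Use the vertical linearisation as new fibre coordinates $w$. They are holomorphic on $X$, so $L=\db+\mu\cdot\partial$, and still $|\mu|_R=O(R)$.

Let $e$ now be the map of section 2.1 for the manifold $Y$. In a chart, $e(z,\xi)=z+\xi+O(\xi^2)$. We look for a retraction of the form $\pi(z,w)=e(z,\xi(z,w))$, where $\xi=\sum_{k\geq1}\xi_k$ and $\xi_k$ is a section of $S^kN^*\otimes TY$. In each chart the equation $L\pi=0$ reads
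\begin{equation}\label{eqxi}
\db\xi=-a(\xi)-\mu\cdot\big(b(\xi)+\partial\xi\big),\qquad a=(\partial_\xi e)^{-1}\partial_{\bar z}e,\quad b=(\partial_\xi e)^{-1}\partial_ze .
\end{equation}
Here $a,b$ are smooth in $(z,\xi)$ and holomorphic in $\xi$, and $a=O(\xi^2)$. So the term of degree $k$ on the right involves only $\xi_1,\dots,\xi_{k-1}$.

By Yau's theorem \cite{Ya}, $Y$ has a K\"ahler metric of negative Ricci curvature. For a section $\zeta$ of $TY$ twisted by any unitary flat bundle, the Bochner--Kodaira formula is
$$\|\db\zeta\|_{L^2}^2=\|\nabla^{1,0}\zeta\|_{L^2}^2-\int_Y\operatorname{Ric}(\zeta,\bar\zeta).$$
Hence $\|\zeta\|_{L^2}\leq C\|\db\zeta\|_{L^2}$. With \eqref{eqell} for $t=s+1$, we get
\begin{equation}\label{eqboch}
\|\zeta\|+\|\partial\zeta\|\leq C_2\|\db\zeta\|,
\end{equation}
where $\partial\zeta$ is computed in each chart and $C_2$ does not depend on the flat bundle.

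A retraction modulo $\mathcal I^M$ gives a solution of \eqref{eqxi} in degrees less than $M$. By \eqref{eqboch} these solutions are unique, so together they define a formal solution $\xi$. Put $x_M=\sum_{k\leq M}(\|\xi_k\|+\|\partial\xi_k\|)R^k$, so that $x_0=0$. By \eqref{eqxi}, \eqref{eqboch} and Cauchy's inequalities for $a$ and $b$, there are $\alpha,C_3>0$, independent of $M$ and $R$, such that
$$x_M\leq\alpha\quad\Longrightarrow\quad x_{M+1}\leq C_3\big(x_M^2+|\mu|_R\big).$$
Decrease $\alpha$ so that $C_3\alpha\leq1/2$, and choose $R$ with $C_3|\mu|_R\leq\alpha/2$. Then $x_M\leq\alpha$ for all $M$. So $\xi$ converges in $C^1$ near $Y$, and $\pi$ is holomorphic.
\end{proof}

\subsection{End of proof of Theorems \ref{thm1} and \ref{thm2}}

\begin{proof}
By Proposition \ref{propinv} we may assume that $\rho$ is centrally Diophantine. Only the passage from formal to holomorphic needs proof.

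If $Y$ is of infinite type, Proposition \ref{propconv} applies to the operator of Proposition \ref{propcoord}. Since $H^s\subset C^1$, the fibre map $W$ converges in $C^1$ near $Y$. Its local expressions are then holomorphic on $X$ and form a vertical linearisation.

Suppose now that the canonical bundle is ample and that $Y$ has a formal tubular neighbourhood. Composing with an automorphism of $N$, we may assume that the isomorphism of each order induces the identity on the normal bundle. Pulling back the fibre coordinates and the projection of $N$, we see that $Y$ is of infinite type and has retractions of all orders. We obtain a vertical linearisation $w_j$ and, by Proposition \ref{propretr}, a holomorphic retraction $\pi$. The pairs $(\pi,w_j)$ glue to a holomorphic map from a neighbourhood of $Y$ to $N$. It is the identity on $Y$ and its differential is invertible along $Y$, so it is an isomorphism of germs.
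\end{proof}

\section{Divergence and stable bundles}

\subsection{Groups with a proper semi-invariant}

Ueda \cite{Ue} obtained divergent examples in codimension one by suspending a non-linearisable germ. A semi-invariant lets us lift such a germ to $V$. We need two classical facts \cite[\S11]{Mi} about a polynomial $f(u)=\lambda u+\cdots$ of degree $D\geq2$, where $|\lambda|=1$ and $\lambda$ is not a root of unity.
\begin{itemize}
\item If $f$ maps a bounded neighbourhood of $0$ into itself, then it is linearisable at $0$.
\item If $\liminf_q|\lambda^q-1|^{1/D^q}=0$, then it is not linearisable (Cremer). Such $\lambda$ form a residual subset of the circle.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm3}]
Let $P$ be a proper semi-invariant, with character $\chi$. We may take it homogeneous, of degree $d\geq1$. Write $G=ZG'$, where $Z$ is the identity component of the centre. The map $\chi:Z\to U(1)$ is onto, hence open, and the topological generators of the torus $Z$ form a residual set. So there is a topological generator $t$ such that $\lambda=\chi(t)$ satisfies Cremer's condition with $D=d+1$. Put
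$$g(x)=(1+P(x))\,tx,\qquad f(u)=\lambda u(1+u)^d .$$
Then $g$ commutes with $G'$, and $P\circ g=f\circ P$.

As $\lambda$ is not a root of unity, $f$ has a formal linearising series, which we write $u\,\psi(u)^d$ with $\psi(0)=1$. The linearisation equation gives $(1+u)\psi(f(u))=\psi(u)$. Therefore the formal map $\hat h(x)=\psi(P(x))x$ commutes with $G'$ and satisfies $\hat h\circ g=t\circ\hat h$.

Choose $k_1,\dots,k_q$, $q\geq1$, generating a dense subgroup of $G'$. Let $Y$ be a compact curve of genus $q+1$. Its fundamental group maps onto a free group of rank $q+1$, and we send the free generators to the germs $g,k_1,\dots,k_q$. Let $X$ be the suspension of this representation. It has a holomorphic retraction $\pi$ onto $Y$, and transverse coordinates $y_j$ which are related by elements of the group generated by these germs. The normal bundle is flat, with holonomy generated by $t,k_1,\dots,k_q$, so its holonomy group is $G$. The maps $(\pi,\hat h(y_j))$ define a formal tubular neighbourhood.

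Suppose that there is a vertical linearisation $w_j$. In the formal coordinates $(\pi,\hat h(y_j))$, its Taylor coefficients are holomorphic sections of the $E_k$, hence parallel. So $w_j=Q(\hat h(y_j))$, where $Q$ is a formal map tangent to the identity and commuting with $G$. Thus $Q\circ\hat h$ converges and conjugates $g$ to the unitary map $t$. It follows that $g$ preserves a bounded neighbourhood $B$ of $0$. Since $P$ is an open map, $P(B)$ is a bounded neighbourhood of $0$, and $f$ maps it into itself. This contradicts the choice of $\lambda$.
\end{proof}

When $G'$ is trivial, the $k_i$ are not needed and the base may be an elliptic curve. Taking for $G$ the scalar matrices and multiplying by a curve gives the divergent embeddings mentioned in section 1.

\subsection{Stable bundles}

Call $N$ strongly indecomposable if it is indecomposable on every connected finite unramified covering of $Y$. This is the case if it is stable on all these coverings.

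\begin{cor}\label{corstable}
The conclusions of Theorem \ref{thm1} hold in each of the following cases.
\begin{itemize}
\item $r\geq2$ and $G$ contains $SU(r)$.
\item $r=2$ and $N$ is strongly indecomposable.
\item $N$ is strongly indecomposable and $\det N$ is torsion.
\end{itemize}
\end{cor}

\begin{proof}
In the first case $G'=SU(r)$ is transitive on the unit sphere, so all semi-invariants are constant. If $N$ is strongly indecomposable, then $G^0$ is irreducible on $V$, for otherwise $N$ would split on the covering defined by $\rho^{-1}(G^0)$. For $r=2$ this forces $G^0\supset SU(2)$.

If $\det N$ is torsion, then $\det\rho$ has finite order by \eqref{eqkahler}, so $G^0\subset SU(r)$. By Schur's lemma the centre of $G^0$ consists of scalars, so it is finite. Hence $G^0$ is semisimple and has no non-trivial character.
\end{proof}

\noindent
\textbf{Example}\\
Let $Y$ be a curve of genus at least $2$, and let $F$ be a bundle of rank $2$ and degree $0$ which is stable on all finite unramified coverings. It is unitary flat by the Narasimhan--Seshadri theorem. By Corollary \ref{corstable}, any embedding of $Y$ formally isomorphic to the zero section of $F$ is holomorphically isomorphic to it, whatever $\det F$ is.

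For $N=S^2F$ the determinant matters. If $\det F$ is torsion, then $G^0=SO(3)$ and Theorem \ref{thm1} applies. Otherwise $G^0=U(1)\cdot SO(3)$, and the discriminant is a proper semi-invariant. Theorem \ref{thm2} then asks for the usual Brjuno condition on the line bundle $\det F$, and Theorem \ref{thm3} shows that some condition is needed for this group.

\section{Conclusion}

For a unitary flat normal bundle on a compact K\"ahler manifold, only the characters of $G^0$ can make the vertical linearisation diverge. For connected groups they can do so exactly when there is a proper semi-invariant. The semisimple part needs no spectral gap, because the logarithmic losses of Lemma \ref{lemSK} occur only once at each doubling of the order.

Several points are left open. We do not claim that the Brjuno condition of Theorem \ref{thm2} is optimal for a given representation, and the counterexamples of Theorem \ref{thm3} are built only for connected groups. The ampleness of the canonical bundle is used only in \eqref{eqboch}; without it, the tangent bundle of $Y$ may bring small divisors of its own. Finally, we have not treated the singular subvarieties of \cite{Si}, nor non-K\"ahler manifolds. Proposition \ref{propgap} applies to them unchanged, but one would need a replacement for the fibre coordinates in the first case, and for the estimate \eqref{eqgrad} in the second.

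\end{document}
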